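\documentclass{llncs}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\QMNC}{\mathrm{QMNC}}
\newcommand{\BQMNC}{\mathrm{BQMNC}}
\newcommand{\QNC}{\mathrm{QNC}}
\newcommand{\QNCf}{\mathrm{QNC}_{\mathrm{f}}}
\newcommand{\BQNCf}{\mathrm{BQNC}_{\mathrm{f}}}
\newcommand{\poly}{\mathrm{poly}}
\def\ket#1{{|}#1\rangle}

\begin{document}

\title{Adaptive depth complexity of measurement-based quantum computation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We prove that feed-forward can be removed altogether from constant-depth one-way computations with classical input and output. The output of such a computation, or of a constant-depth circuit with unbounded fan-out, is a constant-degree polynomial function of the outcomes of fixed, simultaneous one-qubit measurements on a graph state of polynomial size. It can also be obtained from an IQP circuit, that is, from one layer of commuting gates, with each gate acting on at most four qubits. Hence integers can be factorised with an IQP sampler, and IQP circuits cannot be sampled classically, even approximately, unless factorisation is easy. When the classical control is restricted to parities, two rounds of non-Pauli measurements suffice for classical inputs and three for quantum inputs, and neither number can be lowered. The simulations are exact for a fixed set of dyadic angles, and have inverse-polynomial error for arbitrary angles.
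\end{abstract}

\section{Introduction}

In the one-way model of Raussendorf and Briegel \cite{RB01}, a computation is a sequence of one-qubit measurements on a graph state. The outcomes are random, so later bases are normally chosen in the light of earlier outcomes. This feed-forward is what makes the computation sequential. Without it one is left with the commuting, or IQP, computations of Shepherd and Bremner \cite{SB09}. These are believed to be hard to simulate \cite{BJS11,BMS16}, but they have usually been regarded as too weak to run algorithms such as Shor's.

Browne, Kashefi and Perdrix \cite{BKP09} showed that one-way depth agrees, up to a constant factor, with the depth of circuits with unbounded fan-out \cite{HS05}. Constant depth in these models has since proved very powerful. It contains exact threshold gates \cite{TT16} and, at exponential size, every unitary \cite{NSY26}. Folkertsma and Speelman \cite{FS26} compressed any constant $T$-depth to $T$-depth $122$, and then proved that $\QNCf^0=\QNC^1$ \cite{FS26b}.\footnote{We know \cite{FS26b} only through the account in \cite[Section 1.4]{GP26}. It is used only in Corollary \ref{cor:log}.} Grewal and Parham \cite{GP26} reduced every constant-depth fan-out circuit to eleven layers of rotations separated by Clifford circuits. They also simulate it approximately with three rounds of feed-forward, separated by general constant-depth circuits. All these simulations use several successive layers of non-commuting operations.

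In this paper we find how many layers are really needed. Our main result, Theorem \ref{thm:main}, is that \emph{one} layer of commuting gates reproduces the output distribution of any constant-depth measurement pattern, after classical post-processing. In one-way terms, no measurement has to wait for another. If the classical control may only compute parities, as in \cite{BKP09}, the number of rounds of non-Pauli measurements is two for classical inputs and three for quantum inputs. Theorems \ref{thm:low3} and \ref{thm:low2} show that these numbers are optimal. Three rounds are already needed for a single one-qubit gate.

Two restrictions should be noted. We discard ancillas rather than return them to $\ket0$, and for general angles we allow an inverse-polynomial error. The exact and clean simulations of \cite{FS26b,GP26} are therefore not superseded.

Two ingredients of the proof come from earlier work. The first is a correction that depends on a polynomial in the outcomes while reading each outcome linearly. It was developed, in the form of teleportation networks, in \cite{Spe16,FS26,GP26}. The second is that linear reading can be traded for Toffoli gates applied before the measurements \cite{FS26,GP26}. Our additional step is to arrange the whole computation as a sum of Pauli operators over a uniform superposition. All these Toffoli gates then become one change of summation variables, and disappear from the circuit.

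Sections \ref{sec:rounds} and \ref{sec:circ} fix the models. Section \ref{sec:sum} proves the normal form, and Section \ref{sec:angles} extends it to arbitrary angles. Section \ref{sec:iqp} proves the main result and Section \ref{sec:app} gives applications. Section \ref{sec:low} contains the lower bounds.

\section{Measurement patterns and rounds}\label{sec:rounds}

We use the measurement calculus \cite{DKP07}. Qubits that are not inputs start in $\ket+$. The command $E_{i,j}$ is the controlled-$Z$ gate $\Lambda Z$. The command $M_j^\alpha$ measures qubit $j$ in the basis $(\ket0\pm e^{i\alpha}\ket1)/\sqrt2$ and yields a bit $s_j$. A measurement may have angle $(-1)^\sigma\alpha+\tau\pi$, where $\sigma$ and $\tau$ are parities of earlier outcomes, and Pauli corrections are controlled by such parities as well. The depth of a pattern is its number of parallel steps. Parities are free, and any number of commands may read the same outcome in one step.

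Pauli measurements never need to be adaptive \cite{RBB03}, so we count them separately.

\begin{definition}[Rounds]
A pattern has \emph{$r$ rounds} if it consists of the following, in this order:
\begin{itemize}
\item entangling commands, which form its graph;
\item round $0$, made of non-adaptive measurements with angles in $\frac\pi2\mathbb Z$;
\item rounds $1,\dots,r$, made of measurements that depend only on earlier rounds;
\item Pauli corrections on the outputs.
\end{itemize}
\end{definition}

An $r$-round pattern on a graph of bounded degree has depth $O(r+1)$.

Patterns and circuits realise quantum channels. One channel is \emph{within $\varepsilon$} of another if their outputs are at trace distance at most $\varepsilon$ on every input, including inputs entangled with a reference. Families are polynomial-time uniform, with angles computable in time polynomial in the input size and the number of digits. The constructions apply unchanged to non-uniform families. The classes $\BQMNC^0$ and $\BQNCf^0$ consist of the languages decided with polynomially small error by constant-depth, polynomial-size patterns and fan-out circuits respectively.

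\section{Measurement patterns and quantum circuits}\label{sec:circ}

For a Hermitian Pauli operator $P$, put
$$R_P(\theta)=\tfrac12(I+P)+e^{i\theta}\tfrac12(I-P).$$
Thus $R_P(\pi)=P$ and $T=R_Z(\pi/4)$. For a set $A$ of qubits let $Z_A=\prod_{j\in A}Z_j$. We call $R_{Z_A}(\theta)$ a \emph{parity rotation}. The symbol $\propto$ means equality up to a scalar.

\begin{definition}[Rotation depth]
A circuit has \emph{rotation depth} $d$ if it has the form $C_dD_d\cdots C_1D_1C_0$, where each $C_t$ is a Clifford circuit and each $D_t$ is a tensor product of gates $R_Z(\theta)$. A circuit or pattern has \emph{level} $\kappa\ge2$ if all its angles are multiples of $2\pi/2^\kappa$.
\end{definition}

A circuit $V$ with ancillas \emph{simulates} a unitary $U$ if $V(\ket\psi\ket0)=U\ket\psi\otimes\ket\gamma$ for some $\ket\gamma$ independent of $\ket\psi$. Any product of parity rotations has rotation depth one: compute each parity into its own ancilla, rotate, and uncompute.

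The next two lemmas are standard; see \cite{RBB03,DKP07,BKP09} for the first.

\begin{lemma}\label{lem:trans}
Patterns with $r$ rounds and circuits of rotation depth $r$ realise the same channels. The translations take polynomial time, preserve the level, and produce graphs of degree at most three. A pattern or fan-out circuit of depth $D$ has a circuit of rotation depth $O(D)$, of the same level in the case of a pattern.
\end{lemma}

\begin{proof}
Given a pattern, keep each outcome in the measured qubit. A measurement of qubit $j$ becomes the diagonal phase $\exp(-i((-1)^\sigma\alpha+\tau\pi)z_j)$ followed by $H$. Since $(-1)^\sigma z_j=(z_j\oplus\sigma)-\sigma$, this phase is a Clifford gate times two parity rotations. So each round, or each parallel step, costs one layer. Round $0$, the entangling commands and the corrections are Clifford. For fan-out circuits, note that fan-out is Clifford and that a two-qubit gate is a bounded product of Clifford gates and rotations.

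Conversely, write a circuit with the gates $\Lambda Z$ and $J(\alpha)=HR_Z(\alpha)$, and insert $J(0)J(0)=I$ between any two $\Lambda Z$ on the same wire. Replace $J(\alpha)$ by the pattern $X_2^{s_1}M_1^{-\alpha}E_{1,2}$, and push all corrections to the end. The graph has degree at most three. A dependency $\tau$ only relabels an outcome, and so does $\sigma$ when $\alpha\in\frac\pi2\mathbb Z$. Hence all Pauli measurements can be put in round $0$. The sign of a measurement coming from $D_t$ depends only on round $0$ and on $D_1,\dots,D_{t-1}$. Discarded qubits are measured in round $0$ and their outcomes ignored. \qed
\end{proof}

\begin{lemma}\label{lem:phase}
Let $\Phi$ be an integer polynomial of degree at most $k\ge1$ in $N$ bits. Up to a global phase, the gate $\ket y\mapsto e^{2\pi i\Phi(y)/2^\kappa}\ket y$ is a product of at most $(N+1)^k$ parity rotations of level $\kappa+k-1$. In particular it has rotation depth one.
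\end{lemma}

\begin{proof}
Apply to each monomial the identity
$$2^{p-1}y_1\cdots y_p=\sum_{\emptyset\ne A\subseteq\{1,\dots,p\}}(-1)^{|A|-1}\bigoplus_{j\in A}y_j,$$
and merge the rotations with the same $A$. \qed
\end{proof}

Taking $\kappa=1$ covers the phases $(-1)^{f(y)}$ with $f$ a polynomial over $\F$. Cubic $f$ gives level $3$.

\section{Measurement patterns and sums of Pauli operators}\label{sec:sum}

We shall write a circuit as a uniform sum of Pauli operators, with the property that \emph{every} Fourier coefficient of the sum is the circuit up to a known Pauli error. The building block is a rotation controlled by a polynomial $c(s)$ in earlier outcomes.

Let $c$ be a multilinear polynomial over $\F$ of degree at most $k$. Write its monomials as increasing words of indices, forming a set $\mathcal M$, so that $c=\sum_{\mu\in\mathcal M}s^\mu$ with $s^\mu=\prod_{j\in\mu}s_j$. Let $\mathcal N$ consist of the empty word $\emptyset$, all prefixes of words of $\mathcal M$, and one extra element $\top$. For each $\nu\in\mathcal N$, introduce two summation bits $u_\nu,w_\nu$ and two outcome bits $e_\nu,o_\nu$. Put
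$$\ell_\emptyset=0,\qquad \ell_{\nu j}=s_jw_\nu,\qquad \ell_\top=\sum_{\mu\in\mathcal M}w_\mu,$$
where $\nu j$ is the word $\nu$ followed by the index $j$. Define
\begin{equation}\label{eq:gadget}
L(P,\theta,c)=4^{-|\mathcal N|}\sum_{u,w}(-1)^{e\cdot u+o\cdot w+\sum_\nu u_\nu(w_\nu+\ell_\nu)}\;e^{i\theta w_\top}\,P^{u_\emptyset}.
\end{equation}
Whatever the degree of $c$, the exponent of $-1$ is affine in $s$. The coefficient of $s_j$ is the quadratic form $\sum_{\nu:\,\nu j\in\mathcal N}u_{\nu j}w_\nu$ in the new summation bits.

\begin{lemma}\label{lem:gadget}
There are polynomials $\beta$ and $\xi$ in $(s,e,o)$, of degree at most $k+1$, such that for all outcomes
$$L(P,\theta,c)\propto P^\beta\,R_P\big((-1)^\xi c\,\theta\big).$$
\end{lemma}

\begin{proof}
Restrict to the eigenspace $P=(-1)^p$. Summing over $u$ imposes $w_\emptyset=p+e_\emptyset$, and $w_\nu=\ell_\nu+e_\nu$ for $\nu\ne\emptyset$. These equations have exactly one solution:
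$$w_\nu=s^\nu p+\xi_\nu\quad(\nu\neq\top),\qquad w_\top=c\,p+\xi,$$
where $\xi_\emptyset=e_\emptyset$, $\xi_{\nu j}=s_j\xi_\nu+e_{\nu j}$ and $\xi=e_\top+\sum_{\mu\in\mathcal M}\xi_\mu$. Hence $(-1)^{o\cdot w}$ equals $(-1)^{\beta p}$ times a sign independent of $p$, with
$$\beta=o_\top c+\sum_{\nu\ne\top}o_\nu s^\nu.$$
As an integer, $w_\top=\xi+(-1)^\xi c\,p$. This gives the formula, and the degree bounds follow from the expressions for $\beta$ and $\xi$. \qed
\end{proof}

Suppose the state already carries a Pauli error $F$, and let $f\in\F$ be $1$ exactly when $F$ anticommutes with $P$. Then $R_P(\theta)F\propto FR_P((-1)^f\theta)$, so
\begin{equation}\label{eq:step}
L(P,\theta,c)\,F\ \propto\ P^\beta F\;R_P(-2c'\theta)\,R_P(c\,\theta),\qquad c'=c\,(\xi+f)\in\F.
\end{equation}
The wanted rotation has been performed, at the price of a known error of twice the angle. Such errors can be removed by repeated doubling, as in \cite{CDKL01}.

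\begin{lemma}[Normal form]\label{lem:nf}
Fix $d$ and $\kappa$, and let $\omega=e^{2\pi i/2^\kappa}$. Let $U$ be a circuit on $n$ qubits, of rotation depth $d$ and level $\kappa$. One can compute in polynomial time a number $m$, an integer polynomial $\Phi$ in $m$ bits, and polynomial maps $g,h,a,b:\F^m\to\F^n$ such that, for every $s\in\F^m$,
\begin{equation}\label{eq:nf}
2^{-m}\sum_{y\in\F^m}(-1)^{s\cdot y}\,\omega^{\Phi(y)}X^{g(y)}Z^{h(y)}\ \propto\ X^{a(s)}Z^{b(s)}\,U.
\end{equation}
All the degrees are bounded by a constant depending only on $d$ and $\kappa$.
\end{lemma}

\begin{proof}
We first build a family of operators of the more general form
\begin{equation}\label{eq:adaptive}
K_s=2^{-m}\sum_{z\in\F^m}(-1)^{\sum_js_j(z_j+q_j(z))}\,\omega^{\Phi_0(z)}X^{g_0(z)}Z^{h_0(z)},
\end{equation}
where $q_j$ and $\Phi_0$ have degree at most two, and $g_0,h_0$ are linear. We start from $m=0$ and $K=I$, and repeatedly multiply on the left by operators (\ref{eq:gadget}) whose angle has level $\kappa$.

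Such a multiplication preserves the form (\ref{eq:adaptive}). The bits $(u,w)$ are appended to $z$, and the bits $(e,o)$ to $s$. The terms $u_{\nu j}w_\nu$ are added to $q_j$. The other scalar factors of (\ref{eq:gadget}) are absorbed in $\Phi_0$. Finally, if $P=i^tX^vZ^{v'}$ then
$$P^{u_\emptyset}X^{g_0}Z^{h_0}=i^{tu_\emptyset}(-1)^{u_\emptyset v'\cdot g_0}X^{g_0+u_\emptyset v}Z^{h_0+u_\emptyset v'},$$
which adds terms of degree at most two to $\Phi_0$ and keeps $g_0,h_0$ linear.

We maintain $K_s\propto F(s)W$, where $W$ is the part of $U$ treated so far and $F=X^aZ^b$ has polynomial exponents. The bit $f$ in (\ref{eq:step}) is linear in $a$ and $b$.

\emph{Clifford gates.} Up to a phase, every Clifford circuit is a product of rotations $R_P(\pi/2)$, because
\begin{align*}
H&\propto R_Z(\tfrac\pi2)R_X(\tfrac\pi2)R_Z(\tfrac\pi2),&
\Lambda Z&\propto R_{Z_1}(\tfrac\pi2)R_{Z_2}(\tfrac\pi2)R_{-Z_1Z_2}(\tfrac\pi2).
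\end{align*}
For each of them use $L(P,\pi/2,1)$. It has four summation bits and changes no $q_j$. By (\ref{eq:step}) the new error is $P^{\beta+\xi+f}F$, with $\beta$ and $\xi$ linear. So a degree bound $k\ge1$ on $a,b$ is preserved.

\emph{Rotations.} By binary expansion of the angles, each $D_t$ is a product of at most $\kappa$ operators $\prod_iR_{Z_i}(c_i\theta)$, where $\theta=2\pi/2^p$, $1\le p\le\kappa$ and the $c_i$ are bits. We show by induction on $p$ how to insert such an operator between $F$ and $W$, even when the $c_i$ are polynomials in the existing outcomes and $W$ depends on them.

If $p=1$ the operator is Pauli, and it is enough to update $b$. If $p>1$, multiply by the $n$ operators $L(Z_i,\theta,c_i)$, each with fresh variables. Call this a \emph{step}. By (\ref{eq:step}) the result is proportional to
$$Z^\beta F\,\prod_iR_{Z_i}(-2c_i'\theta)\prod_iR_{Z_i}(c_i\theta)\,W,\qquad c_i'=c_i(\xi_i+a_i).$$
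By induction we can now insert $\prod_iR_{Z_i}(2c'_i\theta)$, which cancels the unwanted factor.

There are $\tau\le d\kappa^2$ steps in all. If $a$, $b$ and the $c_i$ have degree at most $k$ before a step, then $a$, $b$ and the $c_i'$ have degree at most $2k+1$ after it. The step adds at most $2n((m+1)^k+1)$ variables. So all degrees stay bounded and $m$ stays polynomial. At the end, $K_s\propto X^{a(s)}Z^{b(s)}U$.

\emph{Change of variables.} The outcome $s_j$ is read only by steps that come after the introduction of $z_j$, and $q_j$ contains only variables introduced by those steps. Hence the equations
$$y_j=z_j+q_j(z)$$
can be solved backwards, from the last variable to the first. They define a bijection of $\F^m$. If $z_j$ is followed by $t$ steps, induction on $t$ shows that it has degree at most $2^t\le2^\tau$ as a polynomial in $y$ over $\F$. Summing over $y$ instead of $z$ turns (\ref{eq:adaptive}) into the left side of (\ref{eq:nf}), with $g=g_0(z(y))$ and $h=h_0(z(y))$.

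It remains to express $\Phi_0(z(y))$ as an integer polynomial. For bits $t_1,\dots,t_N$,
$$t_1\oplus\dots\oplus t_N=\sum_{A\ne\emptyset}(-2)^{|A|-1}\prod_{j\in A}t_j,$$
and the terms with $|A|>\kappa$ vanish modulo $2^\kappa$. Apply this to the monomials of $z_j(y)$. Then $z_j$ is congruent modulo $2^\kappa$ to an integer polynomial of degree at most $\kappa2^\tau$, so we can take $\Phi$ of degree at most $2\kappa2^\tau$. All polynomials have bounded degree and polynomially many variables, so they can be expanded in polynomial time. \qed
\end{proof}

\begin{theorem}\label{thm:exact}
Let $U$ be a circuit on $n$ qubits of constant rotation depth and level. The following circuits, of constant level, can be constructed in polynomial time.
\begin{enumerate}
\item A circuit of rotation depth one which, on each basis state $\ket x$, outputs a string $s$ and the state $X^{a(s)}Z^{b(s)}U\ket x$.
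\item A circuit of rotation depth two which, on each basis state $\ket x$, outputs $U\ket x$.
\item A circuit of rotation depth three which simulates $U$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K_s$ be the left side of (\ref{eq:nf}). We start with the third item. Prepare a register $y$ in $\ket+^{\otimes m}$, and write $x$ for the basis of the data qubits. Apply the phase $\omega^{\Phi(y)}(-1)^{h(y)\cdot x}$. Then apply the phase $(-1)^{g(y)\cdot x}$ between two layers of Hadamard gates on the data, which performs $X^{g(y)}$. After Hadamard gates on $y$ the state is $\sum_s\ket s\otimes K_s\ket\psi$. By Lemma \ref{lem:phase} this has used two rotation layers.

Now prepare $2n$ qubits $(v,v')$ in $\ket+$. Apply the phase $(-1)^{v\cdot a(s)+v'\cdot b(s)}$, which is the third layer, and then Hadamard gates. These qubits hold $\ket{a(s),b(s)}$, so Clifford gates can remove the Pauli error. By (\ref{eq:nf}) the data is left in the state $U\ket\psi$, and the other qubits in a state independent of $\ket\psi$.

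On a basis state, $X^{g}Z^{h}\ket x=(-1)^{h\cdot x}\ket{x+g}$. So the first two layers can be replaced by one. Take a fresh register $v$ in $\ket+^{\otimes n}$ and apply the single phase
\begin{equation}\label{eq:iqp}
\omega^{\Phi(y)}\,(-1)^{h(y)\cdot x+v\cdot(x+g(y))}.
\end{equation}
Hadamard gates on $y$ and $v$ then give $\sum_s\ket s\otimes K_s\ket x$. Measuring $s$ proves the first item, and adding the correction layer proves the second. \qed
\end{proof}

\section{Generalisation to arbitrary angles}\label{sec:angles}

The degrees in Lemma \ref{lem:nf} grow with the level, so we cannot simply round the angles to $O(\log n)$ digits. We synthesise each rotation by a very shallow circuit and then compress that circuit.

\begin{lemma}[{\cite[Theorem 1]{Vas26}}]\label{lem:vas}
Every one-qubit unitary is approximated with error $\delta$ in operator norm by a circuit over $\{H,T,\mathrm{CNOT}\}$ of depth $O(\log\log(1/\delta))$, with $O(\log(1/\delta))$ gates and clean ancillas.
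\end{lemma}

For a rotation, this circuit consists of comparisons with integers read off from $O(\log(1/\delta))$ digits of a sine and a cosine, and one round of amplitude amplification. It is therefore constructed in polynomial time.

The next lemma is a weak form of \cite[Theorem 1.1]{FS26}, which is also proved by repeated halving. We derive it from Theorem \ref{thm:exact} so that uniformity can be checked. The use of catalysts is due to Kim \cite{Kim26}, and the cyclic shift appears in \cite{GP26}.

\begin{lemma}\label{lem:halve}
There is a fixed state $\ket\chi$ with the following property. Every level-$3$ circuit of width $w\ge2$ and rotation depth $D\ge2$ is simulated by a level-$3$ circuit of rotation depth $6$ and width $(Dw)^{D^{O(1)}}$, whose ancillas start in $\ket0$ or in copies of $\ket\chi$. The construction takes time polynomial in this bound and in the size of the given circuit.
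\end{lemma}

\begin{proof}
By Theorem \ref{thm:exact} there are constants $\kappa_0\ge3$ and $c\ge2$ such that a level-$3$ circuit of rotation depth $12$ and width $w$ is simulated in rotation depth $3$, level $\kappa_0$ and width $w^c$. Put $M=2^{\kappa_0}$ and
$$\ket\chi=M^{-1/2}\sum_{t=0}^{M-1}e^{-2\pi it/M}\ket{1_t},$$
where $1_t$ is the $M$-bit string whose only $1$ is in position $t$.

The cyclic shift by $j$ positions multiplies $\ket\chi$ by $e^{2\pi ij/M}$. A controlled shift on a copy of $\ket\chi$ therefore performs $R_Z(2\pi j/M)$ on the control. The shift is the product of the reflections $t\mapsto-t$ and $t\mapsto j-t$, and each reflection is a set of disjoint swaps. A controlled set of disjoint swaps is Clifford-conjugate to a cubic sign, so it has level $3$ and rotation depth one by Lemma \ref{lem:phase}. After increasing $c$, rotation depth $12$ is thus reduced to $6$ at level $3$.

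Pad the given circuit to rotation depth $6\cdot2^J$, with $2^J\le D$. Cut it into blocks of depth $12$ and replace each block as above, with its own ancillas. The depth is halved. Regard the result as a unitary on all its qubits, including the copies of $\ket\chi$, and repeat. The widths satisfy $w_{j+1}\le Dw_j^c$, hence $Dw_{j+1}\le(Dw_j)^c$. After $J$ repetitions the width is at most $(Dw)^{c^J}$, and $c^J\le D^{\log_2c}$. \qed
\end{proof}

\begin{lemma}\label{lem:angles}
There are absolute constants $d_0$ and $\kappa_0$ with the following property. Let $U$ be a circuit on $n$ qubits of constant rotation depth $d$, with arbitrary angles. In time polynomial in its size and in $1/\varepsilon$, one can construct a circuit of rotation depth $d_0$ and level $\kappa_0$ whose channel is within $\varepsilon$ of $U$.
\end{lemma}

\begin{proof}
Replace each rotation by the circuit of Lemma \ref{lem:vas} with $\delta=\varepsilon/(nd)$. The errors add up to at most $\varepsilon$. Apply Lemma \ref{lem:halve} to each of these small circuits separately. Each acquires rotation depth $6$ and width $\exp((\log\log(1/\delta))^{O(1)})$, which is $O(1/\delta)$. The whole circuit now has level $3$ and constant rotation depth $6d$. One more application of Lemma \ref{lem:halve} gives rotation depth $6$ and polynomial width.

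It remains to prepare the copies of $\ket\chi$, all in parallel. With $t$ written in binary, $M^{-1/2}\sum_te^{-2\pi it/M}\ket t$ is a product state prepared by rotations of level $\kappa_0$. A fixed reversible circuit then maps $\ket t$ to $\ket{1_t}$. \qed
\end{proof}

\section{Measurement patterns and commuting circuits}\label{sec:iqp}

An \emph{IQP circuit} prepares $\ket+^{\otimes N}$, applies diagonal gates, and measures every qubit in the $X$ basis. For fixed $x$, the phase (\ref{eq:iqp}) already defines such a circuit. We now reduce the arity of its gates to four. We use perfect randomised encodings, which were applied to shallow quantum circuits in \cite{LG22}.

\begin{lemma}[\cite{IK02,AIK06}]\label{lem:re}
For every function $G$ between finite sets of bit strings of fixed lengths, there is a polynomial map $\widehat G(x,\rho)$ over $\F$, of degree at most three, with the following properties. For each $x$, the map $\rho\mapsto\widehat G(x,\rho)$ is injective. Its images for $x$ and $x'$ coincide if $G(x)=G(x')$, and are disjoint otherwise.
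\end{lemma}

Call an IQP circuit \emph{quartic} if its gates are one-qubit rotations and signs $(-1)^{y_{j_1}\cdots y_{j_p}}$ with $p\le4$.

\begin{lemma}\label{lem:quartic}
Fix $\kappa$, and consider an IQP circuit made of parity rotations of level $\kappa$. Its output distribution is the image, under a polynomial map of bounded degree, of the output distribution of a quartic IQP circuit of level $\kappa$. Both can be constructed in polynomial time.
\end{lemma}

\begin{proof}
Let $M=2^\kappa$. Consider one gate $R_{Z_A}(2\pi j/M)$ and put $\ell=\bigoplus_{i\in A}y_i$. Apply Lemma \ref{lem:re} to $G(\ell,t)=t-j\ell\bmod M$, where $t$ is a $\kappa$-bit integer. Add registers $t,\rho,u$, of bounded size, and replace the gate by the phase
$$e^{2\pi it/M}\,(-1)^{u\cdot\widehat G(\ell,t,\rho)}.$$
The first factor is a product of one-qubit rotations. The exponent in the second has degree at most four in $(y,t,\rho,u)$, since $\ell$ is linear in $y$.

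Suppose that $u$ gives the outcome $e$, and $(t,\rho)$ the outcome $o$. Up to a constant, the amplitude of $y$ is multiplied by
$$\sum_{(t,\rho):\ \widehat G(\ell,t,\rho)=e}e^{2\pi it/M}(-1)^{o\cdot(t,\rho)}.$$
If $e$ is outside the range of $\widehat G$, this outcome never occurs. Otherwise $e$ determines a value $t_0$ of $G$. For each $\ell\in\{0,1\}$ the sum then has exactly one term, with $t\equiv t_0+j\ell$. So it equals $e^{2\pi it_0/M}e^{2\pi ij\ell/M}$ times a sign that depends only on $e$, $o$ and $\ell$.

A sign depending on the single bit $\ell$ has the form $\pm(-1)^{\beta\ell}$. Hence we have applied $Z_A^{\beta}R_{Z_A}(2\pi j/M)$, where $\beta$ is a function of the boundedly many bits $(e,o)$. The error $Z_A^\beta$ commutes with all other gates and flips the final outcomes in $A$. We treat all gates in this way and undo the flips classically. \qed
\end{proof}

\begin{lemma}[\cite{SB09}]\label{lem:graph}
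An IQP circuit made of parity rotations can be sampled by fixed one-qubit measurements on a bipartite graph state, followed by a linear map on the outcomes.
\end{lemma}

\begin{proof}
For each gate $R_{Z_A}(\theta)$, add a vertex joined to the qubits of $A$. Measure it in the basis given by $H$ followed by $M^{-\theta}$, which lies in the $YZ$ plane. The outcome $o$ applies $Z_A^oR_{Z_A}(\theta)$ up to a constant. Measure the original qubits in the $X$ basis and undo the flips classically. \qed
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
Consider a family of measurement patterns, or of circuits with unbounded fan-out, of constant depth and polynomial size. Let $\varepsilon=1/\poly(n)$. Each of the following holds with error at most $\varepsilon$, through a polynomial-time construction.
\begin{enumerate}
\item Let the input be a basis state and let the outputs be measured in the computational basis. The resulting distribution is the image, under a polynomial map of constant degree over $\F$, of a sample from any one of the following:
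\begin{enumerate}
\item a quartic IQP circuit;
\item fixed, simultaneous one-qubit measurements on a bipartite graph state;
\item a one-round pattern.
\end{enumerate}
\item On basis-state inputs, the output state is produced by a two-round pattern.
\item On arbitrary inputs, the channel is realised by a three-round pattern.
\end{enumerate}
The patterns have graphs of degree at most three. The degree of the polynomial map and the level of the angles are absolute constants.

If the family consists of patterns of a fixed level $\kappa$, or of circuits of constant rotation depth and level $\kappa$, all three statements hold with $\varepsilon=0$. The constants then depend on $\kappa$ and on the depth.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:trans} the given channel is realised by a circuit $U$ of constant rotation depth, some of whose qubits start in $\ket0$ and some of which are discarded. In the approximate case, use Lemma \ref{lem:angles} to replace $U$ by a circuit of rotation depth $d_0$ and level $\kappa_0$. Now apply Theorem \ref{thm:exact}. Together with Lemma \ref{lem:trans}, its last two items give statements 2 and 3.

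For statement 1, measure the state of its first item in the computational basis, obtaining a string $t$. Then $t+a(s)$ is distributed as a measurement of $U\ket x$, and we keep the coordinates that are outputs. Lemma \ref{lem:trans} gives (c). The pair $(s,t)$ is the output of the IQP circuit with phase (\ref{eq:iqp}), so Lemmas \ref{lem:phase} and \ref{lem:quartic} give (a). Lemmas \ref{lem:phase} and \ref{lem:graph} give (b). \qed
\end{proof}

Conversely, every sampler in statement 1, together with its post-processing, is a constant-depth fan-out computation. So statement 1 characterises the distributions of the two models. In the same way, statement 2 sharpens the case of constant depth in the equivalence of \cite{BKP09}.

\begin{corollary}
The class $\BQMNC^0=\BQNCf^0$ consists of the languages decided, with polynomially small error, by two-round patterns of polynomial size.
\end{corollary}

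\section{Applications}\label{sec:app}

H{\o}yer and \v{S}palek \cite{HS05} showed that the quantum part of Shor's algorithm can be carried out by uniform constant-depth fan-out circuits of polynomial size. The rest of the algorithm is probabilistic polynomial-time processing, before and after the circuit is sampled.

\begin{corollary}\label{cor:factor}
Integers can be factorised in probabilistic polynomial time with access to a sampler for quartic IQP circuits, or for non-adaptive measurements on graph states. If, for some constant $\eta<1$, a classical polynomial-time algorithm samples every quartic IQP circuit within total variation distance $\eta$, then integers can be factorised classically in probabilistic polynomial time.
\end{corollary}

\begin{proof}
Even numbers and perfect powers are handled classically. For any other composite number, run polynomially many independent attempts of Shor's algorithm side by side. This is still a constant-depth circuit, and one sample of it reveals a proper factor with probability at least $1-(1-\eta)/4$. Apply Theorem \ref{thm:main} with $\varepsilon=(1-\eta)/4$. Any sampler within distance $\eta$ of the resulting IQP circuit reveals a factor with probability at least $(1-\eta)/2$. Factors can be checked, so we repeat until one is found, and recurse. \qed
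\end{proof}

The known argument for the hardness of approximate IQP sampling rests on average-case conjectures about counting problems \cite{BMS16}. It concerns cubic or two-local gates, whereas Corollary \ref{cor:factor} needs quartic ones. In return, the assumption is a standard one and the samples can be checked classically, since a valid sample yields a factor. Such a test was proposed in \cite{SB09} on the basis of a different problem, and was later broken \cite{KM23}.

Folkertsma and Speelman \cite{FS26b} prove that every logarithmic-depth circuit is implemented exactly by a constant-depth fan-out circuit of polynomial size. Nehoran, Slote and Yuen \cite[Theorem 1]{NSY26} prove that every $n$-qubit unitary is implemented exactly by a constant-depth fan-out circuit with $2^{O(n)}$ ancillas. Applying Theorem \ref{thm:main} to these circuits gives two more consequences, which we state without uniformity.

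\begin{corollary}\label{cor:log}
Theorem \ref{thm:main} holds, with inverse-polynomial error, for polynomial-size circuits of logarithmic depth. Up to this error and to constant-degree post-processing, quartic IQP circuits and $\QNC^1$ circuits sample the same distributions.
\end{corollary}

\begin{corollary}
Every $n$-qubit unitary is realised within $\varepsilon$ by a three-round pattern of size $2^{O(n)}\poly(1/\varepsilon)$.
\end{corollary}

\section{Fewer rounds}\label{sec:low}

A pattern with zero rounds is a stabiliser computation. It can be simulated classically and its probabilities are rational, so it cannot even sample a measurement of $HT\ket+$ exactly. We now show that the other two numbers in Theorem \ref{thm:main} cannot be lowered either. By Lemma \ref{lem:trans} it is enough to consider circuits.

\begin{theorem}\label{thm:low3}
No two-round pattern, whatever its size and its angles, is within a distance smaller than $2^{-10}$ of the one-qubit gate $U=THTHT$.
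\end{theorem}

\begin{proof}
Suppose that $C_2D_2C_1D_1C_0$, on $N$ qubits, is within $\delta$ of $U$. Define the isometries $W\ket\psi=C_1D_1C_0(\ket\psi\ket0)$ and $V=C_2D_2W$.

The states $C_0(\ket\psi\ket0)$ form a stabiliser code. Its stabiliser is an isotropic subspace $S\subset\F^{2N}$ of dimension $N-1$. The products of $Z$ operators form a subspace $\mathcal Z=\mathcal Z^\perp$ of dimension $N$. Since $(\mathcal Z\cap S^\perp)^\perp=\mathcal Z+S$, we have
$$\dim(\mathcal Z\cap S^\perp)=1+\dim(\mathcal Z\cap S).$$
So some product of $Z$ operators acts on the code as $\pm P$, with $P\in\{X,Y,Z\}$. It commutes with $D_1$. Hence there is a Pauli operator $P'$ with $P'W=WP$.

For $Q\in\{X,Z\}$, acting on the output qubit, put $O_Q=U^\dagger QU$ and $M_Q=D_2^\dagger C_2^\dagger QC_2D_2$. The hypothesis gives $\|V^\dagger QV-O_Q\|\le2\delta$. Therefore, for unit $\psi$,
$$\|(QV-VO_Q)\psi\|^2=2\,\mathrm{Re}\,\langle\psi|O_Q(O_Q-V^\dagger QV)|\psi\rangle\le4\delta,$$
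that is, $\|M_QW-WO_Q\|\le2\sqrt\delta$.

Each of $P'$, $M_X$ and $M_Z$ is a diagonal matrix times a product of $X$ operators. So $(P'M_X)^2$ and $(P'M_Z)^2$ are diagonal, and they commute. Their product, in either order, contains four factors $M_Q$. Moving $W$ through the two products gives
$$\big\|[(PO_X)^2,(PO_Z)^2]\big\|\le16\sqrt\delta.$$

Write $UPU^\dagger=p\cdot\sigma$, where $p$ is a unit vector and $\sigma=(X,Y,Z)$. Conjugation by $U$ turns $(PO_X)^2$ into a scalar plus $2ip_x(p\times e_x)\cdot\sigma$, and similarly for $Z$. Since $(p\times e_x)\times(p\times e_z)=-p_y\,p$, the commutator has norm $8|p_xp_yp_z|$. The vector $p$ is a column of the rotation matrix of $U$, which is
$$\frac12\begin{pmatrix}1-c&\ -1-c&\ 1\\1+c&\ -1+c&\ -1\\1&\ 1&\ 2c\end{pmatrix},\qquad c=\frac1{\sqrt2}.$$
In every column $|p_xp_yp_z|\ge1/16$. Hence $16\sqrt\delta\ge1/2$. \qed
\end{proof}

The argument for classical inputs is that of \cite{HCLB11,Mori19} for non-adaptive computation. We include it because our model also has a round of Pauli measurements.

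\begin{theorem}\label{thm:low2}
A circuit of rotation depth one whose output qubit is exactly the AND of $k$ input bits contains at least $2^k-2$ rotations. Consequently, some function is computed exactly by polynomial-size patterns of constant depth and level, but not by polynomial-size one-round patterns.
\end{theorem}

\begin{proof}
Let the circuit be $C_1DC_0$, where $D$ has $N$ nontrivial angles $\theta_j$. Put $\ket\phi=C_0\ket0$. Then $C_0\ket{x,0}=F_x\ket\phi$ for a Pauli operator $F_x$ whose $X$ part $(\ell_j(x))_j$ is linear in $x$. The output observable pulls back through $C_1$ to a Pauli operator $Q$, with $X$ part $u$. We have $F_x^\dagger QF_x=(-1)^{\ell_0(x)}Q$ with $\ell_0$ linear, and
\begin{equation}\label{eq:mono}
F_x^\dagger D^\dagger QDF_x\ket z=(-1)^{\ell_0(x)}\exp\Big(-i\sum_{j:\,u_j=1}\theta_j(-1)^{z_j+\ell_j(x)}\Big)\,Q\ket z.
\end{equation}
By exactness, $\ket\phi$ is an eigenvector of this operator with eigenvalue $(-1)^{\mathrm{AND}(x)}$. Fix $z$ with $\langle z\ket\phi\ne0$, and compare the coefficients of $\ket{z+u}$. We obtain $(-1)^{\mathrm{AND}(x)}=e^{i\pi\Psi(x)}$, where
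$$\Psi(x)=\gamma+\ell_0(x)+\sum_j\gamma_j(-1)^{\ell_j(x)}$$
for real constants $\gamma,\gamma_j$, at most $N$ of the $\gamma_j$ being nonzero. So $\Psi$ has at most $N+2$ nonzero Fourier coefficients. But $\Psi$ takes integer values, and is odd at exactly one point. Every sum $\sum_x\pm\Psi(x)$ is thus odd, and all $2^k$ coefficients are nonzero.

A tree of Toffoli gates computes the AND of $k$ bits at level $3$ and rotation depth $O(\log k)$. By Lemma \ref{lem:halve}, constant depth and level suffice with size $\exp((\log k)^{O(1)})$. Taking $k=\lceil\log^2n\rceil$ gives the second claim. \qed
\end{proof}

Allowing bounded error does not make one round with parity control useful for decision problems. By (\ref{eq:mono}), the expectation of the output is the mean of an efficiently computable function of modulus at most one, over samples $z$ of a stabiliser state. It can therefore be estimated classically, as in \cite{VdN11}. So the post-processing in statement 1 of Theorem \ref{thm:main} must be nonlinear unless $\BQMNC^0\subseteq\mathrm{BPP}$.

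\section{Conclusion}

Browne, Kashefi and Perdrix traced the power of constant-depth one-way computation to the parities computed between measurements. We have shown that, for classical outputs, these are not needed. It is enough to apply commuting entangling gates once, to measure once, and to leave all classical work to the end. With parity control alone, the hierarchy of non-Pauli rounds stops at two for classical inputs and at three for quantum inputs.

Several questions remain. Our polynomial bounds have very large exponents, and the constructions are not practical as they stand. We do not know whether cubic signs can replace quartic ones, which would give factorisation in $T$-depth one. The graph in statement 1(b) of Theorem \ref{thm:main} has unbounded degree, and the bounded-degree version uses a round of Pauli measurements. Removing both would place factorisation within reach of ordinary constant-depth circuits with classical post-processing. Finally, it is open whether three rounds suffice \emph{exactly} for arbitrary real angles.

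\end{document}
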